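\documentclass[11pt]{article}
\usepackage{a4}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\def\<{\langle}
\def\>{\rangle}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\ar{\rightarrow}
\def\cS{\mathcal S}
\def\cF{\mathcal F}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\pr}{\noindent {\it Proof.\quad}}

\begin{document}

\title{On the linearity of graphs of groups with abelian vertex groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which fundamental groups of finite graphs of finitely generated virtually abelian groups are linear, and which are $\Z$-linear. This proves the conjecture of Metaftsis, Raptis and Varsos on trees of abelian groups and disproves their conjecture on graphs. We also show that residually finite tubular groups and fundamental groups of compact $3$-manifolds are $\Z$-linear.
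\end{abstract}

\section{Introduction}

Given a commutative ring $R$, a group is {\it $R$-linear} if it embeds in some $\GL_n(R)$, and it is {\it linear} if it is $R$-linear for some $R$. Finitely generated linear groups are residually finite, a fact which goes back to Mal'cev \cite{malcev}. The converse fails already for amalgams of linear groups \cite{wehrfritz,ds,dt}, but it does hold in some families. Metaftsis, Raptis and Varsos \cite{mrv} proved that an HNN-extension of a finitely generated abelian group, with proper associated subgroups, is $\Z$-linear exactly when it is residually finite. They conjectured that every tree of finitely generated abelian groups has linear fundamental group, and that for a graph of such groups linearity is equivalent to residual finiteness.

Several cases have been studied. Edge groups of finite index are treated in \cite{rtv1}, and Tsipa \cite{tsipa} gave sufficient conditions for the $\Z$-linearity of certain roses and stars of groups. The closest result is due to Wise \cite{wise1}. He proved the second conjecture for {\it tubular} groups, where the vertex groups are $\Z^2$ and the edge groups are $\Z$. His representations are over the polynomial ring $\Z[u]$.

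In this paper we settle the problem for an arbitrary finite graph of finitely generated virtually abelian groups. Let $G$ be its fundamental group and $T$ its standard tree. After collapsing edges we may assume that the graph is {\it reduced}: an edge whose group maps onto an adjacent vertex group is a loop. A loop is {\it ascending} if its group maps onto the vertex group at exactly one of its two ends. Consider the following condition on the vertex stabilizers.
\begin{itemize}
\item[(F)] {\it For each vertex $v$ of $T$, the subgroups $G_v\cap G_w$, where $w$ runs over the vertices of $T$, fall into finitely many commensurability classes.}
\end{itemize}
Two subgroups are commensurable here if their intersection has finite index in both. Our main result (Theorem \ref{main}) says that {\it $G$ is linear if and only if it is residually finite and satisfies {\rm (F)}, and that $G$ is $\Z$-linear if and only if, in addition, there is no ascending loop.}

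It follows that the first conjecture of \cite{mrv} is true, even over $\Z$ (Corollary \ref{trees}). The second is false, already for the base group $\Z^2$ and two stable letters: the group
\begin{equation}\label{example}
\< a,b,s,t \mid [a,b]=1,\ sas^{-1}=ab,\ sbs^{-1}=b,\ tat^{-1}=a\>
\end{equation}
is residually finite and is not linear over any commutative ring (Corollary \ref{counter}). On the other hand, (F) is often automatic (Corollary \ref{automatic}). In this way we recover the theorem of \cite{mrv}, and we replace $\Z[u]$ by $\Z$ in the theorem of Wise. In particular Gersten's free-by-cyclic group \cite{gersten} is $\Z$-linear.

The representations come from a combination theorem for groups acting on trees (Theorem \ref{reflections}). As in the work of Shalen \cite{shalen}, Douba and Tsouvalas \cite{dt}, Wise \cite{wise1} and Wu and Ye \cite{wy}, edge groups are recognized by a matrix entry. Those authors then follow the leading coefficient in an indeterminate. We ask the entry to be non-negative and use reflections of the kind studied by Tits and Vinberg \cite{vinberg}, so that no indeterminate is needed over $\Z$. Convexity was used earlier by Danciger, Gu\'eritaud and Kassel \cite{dgk} to show that free products of $\Z$-linear groups are $\Z$-linear. As a side result we obtain that all compact $3$-manifold groups are $\Z$-linear (Corollary \ref{three}). Their linearity over $\C$ was proved recently in \cite{wise2} and \cite{wy}.

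When there is an ascending loop our representations are over $\Q[u]$, and we do not know whether they can always be taken over $\Q$.

\section{On the quotients of graphs of finitely generated free abelian groups}

We use the conventions of \cite{serre}. An edge $e$ is oriented, with origin $o(e)$, terminus $t(e)$ and inverse $\bar e$, and groups act on trees without inversions. The stabilizer of $x$ in a group $N$ is $N_x$. If $N$ acts on a tree and $e$ is an edge, then a non-empty product of elements taken alternately from $N_{o(e)}\setminus N_e$ and $N_{t(e)}\setminus N_e$ is non-trivial. We call it an {\it alternating product at $e$}. A subgroup $A$ of an abelian group $L$ is {\it isolated} if $L/A$ is torsion-free. The {\it isolated closure} $\widehat A$ of $A$ is the preimage of the torsion subgroup of $L/A$.

Throughout this section $N$ is the fundamental group of a graph of groups over a finite connected graph $Y$, with standard tree $T$. The vertex groups $L_v$ and edge groups $L_e=L_{\bar e}$ are free abelian of rank at most $r$. Following \cite{hww}, we call the graph of groups {\it primitive} if each edge group is isolated in the vertex groups at both of its ends. The next fact is well known.

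\begin{lemma}\label{rf}
If the graph of groups is primitive, then $N$ is residually finite.
\end{lemma}

\pr Edge groups are direct factors of vertex groups, so the groups $L_v/L_v^m$ and $L_e/L_e^m$ form a graph of finite groups. Its fundamental group is a virtually free quotient of $N$. Since the groups $L_v$ and $L_{o(e)}/L_e$ are free abelian, a given non-trivial reduced word remains non-trivial and reduced for large $m$. \qed

\bigskip

For the rest of the section we assume (F). We shall construct affine representations which kill a given edge group, and as little else of an adjacent vertex group as possible. For tubular groups Wise \cite{wise1} uses one unipotent block for each edge slope. In general we need more blocks, and their multiplicities have to be balanced.

Let $k=\Q$, or let $k=\Z$ and assume that the graph of groups is primitive. Write $L^*=\Hom(L,k)$. In both cases the restriction maps $\res_e:L_{o(e)}^*\ar L_e^*$ are onto. For a submodule $S$ of $L_{o(e)}^*$ put
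$$S\cdot e=\res_{\bar e}^{-1}(\res_e S)\leq L_{t(e)}^*.$$
Let $\cS_v$ be the set of all submodules $0\cdot e_1\cdots e_n$ of $L_v^*$, where $n\geq0$ and $e_1,\ldots,e_n$ is a path in $Y$ ending at $v$. Backtracking is allowed.

\begin{lemma}\label{finite}
Each $\cS_v$ is finite.
\end{lemma}

\pr Let first $k=\Q$. Identify $L_v$ with the stabilizer of a vertex $\tilde v$ of $T$, and lift the path to one ending at $\tilde v$. The map $\res_e$ takes the annihilator of a subgroup $A\leq L_{o(e)}$ onto the annihilator of $A\cap L_e$. So, by induction on $n$, the space $0\cdot e_1\cdots e_n$ is the annihilator of the pointwise stabilizer of the lifted path. This stabilizer is a finite intersection of groups $N_{\tilde v}\cap N_w$. Commensurable subgroups have the same annihilator, and the claim follows from (F).

Now let $k=\Z$. The operation $S\mapsto S\cdot e$ commutes with tensoring by $\Q$, so the members of the sets $\cS_v$ have only finitely many isolated closures. It is therefore enough to bound $\tau(S)=[\widehat S:S]$. Let $S\in\cS_{o(e)}$ and $P=\ker\res_e$. Then
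$$L_{t(e)}^*/(S\cdot e)\cong L_{o(e)}^*/(S+P),$$
so $\tau(S\cdot e)=\tau(S+P)$. If this quotient has the same rank as $L_{o(e)}^*/S$, then $P\leq\widehat S$ and $\tau(S+P)\leq\tau(S)$. Otherwise its rank is smaller, and
$$\tau(S+P)=\tau(\widehat S+P)\,[\widehat S+P:S+P]\leq c\,\tau(S),$$
where $c$ is the largest of the finitely many numbers $\tau(\widehat S+P)$. Along any path the rank drops at most $r$ times. Hence $\tau(S)\leq c^r$ for all $S\in\cS_v$. \qed

\begin{lemma}\label{weights}
There are positive integers $m_v(S)$, $S\in\cS_v$, such that for every edge $e$ and every submodule $C$ of $L_e^*$,
\begin{equation}\label{balance}
\sum_{S\in\cS_{o(e)},\ \res_eS=C}m_{o(e)}(S)=\sum_{S\in\cS_{t(e)},\ \res_{\bar e}S=C}m_{t(e)}(S).
\end{equation}
\end{lemma}

\pr Let the {\it size} of a finitely generated $k$-module be the pair formed by its rank and the order of its torsion submodule. In the lexicographic order a proper quotient has smaller size. Consider the finite set of sizes of the modules $L_w^*/S'$, for all $w$ and all $S'\in\cS_w$. For $S\in\cS_v$ let $\ell(S)$ be the number of members of this set that exceed the size of $L_v^*/S$. Then $S'\subsetneq S$ in $\cS_v$ implies $\ell(S')<\ell(S)$. Put $D=\max_v|\cS_v|$ and define $m_v$ recursively by
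$$\sum_{S'\in\cS_v,\ S'\subseteq S}m_v(S')=D^{\ell(S)}.$$
By induction $0<m_v(S)\leq D^{\ell(S)}$, because the sum has at most $D-1$ other terms, each positive and at most $D^{\ell(S)-1}$.

Put $\cS_e=\res_e(\cS_{o(e)})$. If $C=\res_eS\in\cS_e$, then $\res_{\bar e}^{-1}C=S\cdot e$ belongs to $\cS_{t(e)}$ and maps onto $C$. By symmetry $\cS_e=\cS_{\bar e}$, and also $\res_e^{-1}C\in\cS_{o(e)}$. The quotients by these two preimages of $C$ are both isomorphic to $L_e^*/C$. Therefore
$$\sum_{\res_eS\subseteq C}m_{o(e)}(S)=D^{\ell(\res_e^{-1}C)}=D^{\ell(\res_{\bar e}^{-1}C)}=\sum_{\res_{\bar e}S\subseteq C}m_{t(e)}(S).$$
Induction on $C$ in the finite partially ordered set $\cS_e$ gives (\ref{balance}). For $C\notin\cS_e$ both sums in (\ref{balance}) are empty. \qed

\begin{proposition}\label{affine}
Let $N$ and $k$ be as above, and assume {\rm (F)}.
\begin{enumerate}
\item There is a homomorphism $\pi_0:N\ar\GL_{r+1}(k)$ which is injective on every vertex stabilizer.
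\item For each edge $e$ of $T$ there are a finite index subgroup $N^e$ of $N$, containing all vertex stabilizers, and a homomorphism $\pi_e:N^e\ar\GL_{r+1}(k)$ such that $\ker\pi_e\cap N_{o(e)}$ is the isolated closure of $N_e$ in $N_{o(e)}$.
\end{enumerate}
\end{proposition}

\pr Suppose that we are given submodules $S_v\leq L_v^*$ with $\res_eS_{o(e)}=\res_{\bar e}S_{t(e)}$ for all edges $e$. Choose homomorphisms $q_v:L_v\ar k^r$ whose coordinates generate $S_v$. Two epimorphisms from $k^r$ onto a free $k$-module differ by an automorphism of $k^r$. So there are $g_e\in\GL_r(k)$, with $g_{\bar e}=g_e^{-1}$, such that $q_{o(e)}=g_eq_{t(e)}$ on $L_e$. Send $a\in L_v$ to the translation by $q_v(a)$, and $e$ to $g_e$. The relations of the path group are preserved, and we obtain a homomorphism from the fundamental group to $k^r\rtimes\GL_r(k)\leq\GL_{r+1}(k)$. Its kernel on $L_v$ is the common kernel of the members of $S_v$. The choice $S_v=L_v^*$ proves (1).

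For (2) let $\Omega_v$ be a set containing $m_v(S)$ elements labelled $S$, for each $S\in\cS_v$. By (\ref{balance}), for each edge $f$ of $Y$ there is a bijection $\Omega_{o(f)}\ar\Omega_{t(f)}$ such that the labels of corresponding elements have the same restriction to $L_f$. Use inverse bijections for inverse edges. This defines a finite covering of $Y$ with fibres $\Omega_v$.

Denote the image of $e$ in $Y$ again by $e$, and let $v=o(e)$ be the base point. After conjugation we may assume that $N_{o(e)}=L_v$ and $N_e=L_e$. As $\ker\res_e=0\cdot\bar e\in\cS_v$, some vertex over $v$ has the label $\ker\res_e$. Let $Y'$ be its component, based at that vertex, and let $N^e$ be the preimage of $\pi_1(Y')$ under $N\ar\pi_1(Y)$. Then $N^e$ has finite index, contains all vertex stabilizers, and is the fundamental group of the graph of groups pulled back to $Y'$. Apply the first paragraph to the labels on $Y'$. The common kernel of the members of $\ker\res_e$ is the isolated closure of $L_e$, as required. \qed

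\section{On the abelian subgroups of linear groups}

We now show that (F) is necessary. The idea is that infinitely many subspaces can be deformed in an algebraic family, and that at a generic member the direction of deformation is almost central in the centralizer.

\begin{proposition}\label{generic}
Let $G$ be a finitely generated linear group, $K\leq G$ a free abelian group of finite rank, and $\mathcal U$ an infinite set of subspaces of $V=K\otimes\Q$. Then there are $U\in\mathcal U$ and $b\in K\setminus U$ such that $\<b,y\>$ is solvable for every $y\in G$ which centralizes a finite index subgroup of $K\cap U$.
\end{proposition}

\pr We have $G\leq\GL_n(R)$ with $R$ finitely generated. The nilradical of $R$ is nilpotent and is a finite intersection of prime ideals. So there are finitely many representations $\rho_j:G\ar\GL_n(F_j)$ over algebraically closed fields whose kernels have nilpotent intersection. We take $F_j=\C$ in characteristic zero. It suffices to make each $\rho_j(\<b,y\>)$ solvable.

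Let $\rho_j(a)=s_j(a)u_j(a)$ be the Jordan decomposition. On $K$ the maps $s_j$ and $u_j$ are homomorphisms with commuting images, and $s_j$ is a sum of characters. We may replace $K$ by a subgroup of finite index. So assume that $u_j$ is trivial on $K$ in positive characteristic, and that $\chi/\chi'$ has torsion-free image whenever $\chi,\chi'$ are characters of the same $s_j$. Each $\ker(\chi/\chi')$ is then of the form $K\cap W$ for a subspace $W$ of $V$. Let $\mathcal W$ be the finite set of these subspaces. In characteristic zero, extend $\log u_j$ to a linear map $\lambda_j:V\otimes\C\ar M_n(\C)$.

Passing to an infinite subset of $\mathcal U$, we may assume that $V=V_1\oplus V_2$ and that each member of $\mathcal U$ is the graph $U_\theta$ of some $\theta\in\Hom(V_1,V_2)$. We may also assume that the Zariski closure $X$ of these points $\theta$ in $\Hom(V_1,V_2)\otimes\C$ is irreducible. It has positive dimension. Since $X$ is the closure of a set of rational points, its ideal is generated by rational polynomials. For $\theta\in X$ and $F_j=\C$, let $Z_{j,\theta}$ be the centralizer in $M_n(\C)$ of the matrices $\lambda_j(x+\theta x)$, $x\in V_1$. The following conditions hold on a non-empty open subset of $X$.
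\begin{enumerate}
\item[(i)] If $W\in\mathcal W$ and $W\otimes\C$ contains the graph of $\theta$, then it contains the graph of every point of $X$.
\item[(ii)] Each $\dim Z_{j,\theta}$ takes its least value on $X$.
\end{enumerate}
Choose $U=U_\theta\in\mathcal U$ with $\theta$ in this subset. The Zariski tangent space of $X$ at $\theta$ is non-zero and is defined by rational equations, so it contains a rational $\psi\neq0$. Choose $x\in V_1$ such that $b=\psi x$ is a non-zero element of $K$. As $b\in V_2$, we have $b\notin U$.

Let $y$ centralize a finite index subgroup $A$ of $K\cap U$. Then $\rho_j(y)$ commutes with $s_j(A)$ and $u_j(A)$. Suppose that $\rho_j(y)$ has a non-zero block between the eigenspaces of $\chi$ and $\chi'$. Then $\chi=\chi'$ on $A$, so the corresponding $W$ contains $U$. By (i), $x+\theta'x\in W\otimes\C$ for all $\theta'\in X$. Differentiating along $\psi$ gives $b\in W$, that is, $\chi(b)=\chi'(b)$. Hence $\rho_j(y)$ commutes with $s_j(b)$. This finishes the case of positive characteristic.

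In characteristic zero put $Z=Z_{j,\theta}$, and let $z\in Z$. By (ii) the linear system defining $Z_{j,\theta'}$ has constant rank for $\theta'\in X$ near $\theta$. By Cramer's rule, $z$ extends to a regular function $z(\theta')\in Z_{j,\theta'}$ on a neighbourhood of $\theta$ in $X$. Differentiate the Lie bracket identity $[\lambda_j(x+\theta'x),z(\theta')]=0$ along $\psi$. With $a=x+\theta x$ we get
$$[\lambda_j(b),z]+[\lambda_j(a),z']=0$$
for some $z'\in M_n(\C)$. So for every $z_1\in Z$,
$$\tr([\lambda_j(b),z]z_1)=-\tr(z'[z_1,\lambda_j(a)])=0.$$
Thus $\lambda_j(b)$ is central in $Z$ modulo the ideal $J=\{z\in Z\mid\tr(zZ)=0\}$. All positive powers of an element of $J$ have trace zero, so $J$ is nil and hence nilpotent. The matrices $\rho_j(y)$, $s_j(b)$ and $u_j(b)=\exp\lambda_j(b)$ are units of $Z$ which commute modulo $J$. Therefore the derived subgroup of $\rho_j(\<b,y\>)$ lies in the nilpotent group $1+J$. \qed

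\begin{proposition}\label{necessary}
Let $G$ be the fundamental group of a finite reduced graph of finitely generated virtually abelian groups. If $G$ is linear, then {\rm (F)} holds.
\end{proposition}

\pr Suppose that (F) fails at $v$, and let $K$ be a free abelian subgroup of finite index in $G_v$. The groups $K\cap G_w$ span infinitely many subspaces $U_w$ of $K\otimes\Q$. Let $U_w$ and $b$ be given by Proposition \ref{generic}. No non-trivial power of $b$ fixes $w$. Let $e$ be the first edge of the geodesic from $v$ to $w$ which is fixed by no non-trivial power of $b$. Some non-trivial power $c$ of $b$ lies in an abelian subgroup of finite index in $G_{o(e)}$. Hence $c$ centralizes a finite index subgroup of $G_e$, and $G_e$ has infinite index in $G_{o(e)}$.

It follows that $G_e\neq G_{t(e)}$. Otherwise $e$ would cover a loop and $G_e$ would be isomorphic to $G_{o(e)}$, whose rank is larger. There is $z\in G_{t(e)}\setminus G_e$ with $zG_ez^{-1}$ commensurable with $G_e$. Indeed, if $G_e$ has finite index in $G_{t(e)}$ any $z$ will do, and if not we take $z$ in an abelian subgroup of finite index in $G_{t(e)}$.

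Now $y=zcz^{-1}$ centralizes a finite index subgroup of $G_e$. Since $K\cap G_w\leq G_e$, it centralizes a finite index subgroup of $K\cap U_w$. So $\<c,y\>$ is solvable. But every non-empty reduced word in $c$ and $y$ is an alternating product at $e$, so $\<c,y\>$ is free of rank two, a contradiction. \qed

\begin{corollary}\label{counter}
The group {\rm (\ref{example})} is residually finite and is not linear.
\end{corollary}

\pr It is the fundamental group of a primitive graph of groups with two loops and one vertex group $K=\<a,b\>$, so Lemma \ref{rf} applies. For $g=s^jt$ we have $K\cap gKg^{-1}=\<ab^j\>$. Hence (F) fails. \qed

\bigskip

If we enlarge the base group to $K\times\Z$ and keep the same associated subgroups, the same proof gives an example in which all associated subgroups have infinite index.

\section{Linearity of graphs of groups}

Let $k$ be $\Z$ or $\Q$, and let a group $G$ act on a tree. We say that an edge $e$ is {\it $k$-detected} if there are a $kG$-module $M$, free of finite rank over $k$, a vector $x\in M$ and a linear form $f:M\ar k$ such that the stabilizer $C$ of the pair $(x,f)$ in $G$ satisfies
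$$f(x)=0,\qquad f(gx)>0\ \mbox{ for all } g\in G\setminus C,\qquad C\cap G_{o(e)}=G_e.$$
This property depends only on the orbit of $e$.

\begin{theorem}\label{reflections}
Let $G$ act on a tree $T$ with finitely many orbits of edges, and suppose that every edge is $k$-detected. Put $R=\Z$ if $k=\Z$, and $R=\Q[u]$ if $k=\Q$. Then there is a homomorphism $G\ar\GL_n(R)$ whose kernel acts trivially on $T$.
\end{theorem}

\pr If $k=\Z$ put $u=4$. If $k=\Q$ order $R$ by the sign of the leading coefficient. In both cases $uc\geq4$ for every positive $c\in k$.

Let $e_1,\ldots,e_p$ represent the orbits of oriented edges, with data $M_i,x_i,f_i,C_i$. Put
$$E=\bigoplus_{i=1}^p\bigl(R\oplus(R\otimes_kM_i)\bigr),\qquad I=\bigsqcup_{i=1}^pG/C_i,$$
where $G$ acts trivially on the summands $R$. For $\iota=gC_i\in I$, let $\alpha_\iota\in E$ have $i$-th component $(2,-u\,gx_i)$ and all other components $(-2,0)$. Let $\phi_\iota$ be the linear form which takes a vector with $i$-th component $(c,y)$ to $c+f_i(g^{-1}y)$. Let $\omega\in E$ have all components $(-1,0)$. Since $\phi_{gC_i}(\alpha_{hC_i})=2-uf_i(g^{-1}hx_i)$, we have
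$$\phi_\iota(\alpha_\iota)=2,\qquad\phi_\iota(\alpha_\kappa)\leq-2\ \ (\kappa\neq\iota),\qquad\phi_\iota(\omega)=-1.$$
The maps $\sigma_\iota(y)=y-\phi_\iota(y)\alpha_\iota$ are involutions of $E$, and $g\sigma_\iota g^{-1}=\sigma_{g\iota}$.

We claim that $\sigma_{\iota_s}\cdots\sigma_{\iota_1}\neq1$ if $s\geq1$ and consecutive indices are distinct. Put $\omega_j=\sigma_{\iota_j}\cdots\sigma_{\iota_1}\omega$. We show by induction that for $j\geq1$ we have $\phi_{\iota_j}(\omega_j)>0$ and there is a finite expression
$$\omega_j=\omega+\sum_\kappa c_\kappa\alpha_\kappa,\qquad c_\kappa\geq0,\qquad c_{\iota_j}>\sum_{\kappa\neq\iota_j}c_\kappa.$$
Start from $\omega_0=\omega$ with all coefficients zero. Given the expression for $\omega_j$, put $\iota=\iota_{j+1}$ and $d=\sum_{\kappa\neq\iota}c_\kappa$. Then $d\geq c_\iota$: this is clear if $j=0$, and otherwise $d\geq c_{\iota_j}>c_\iota$. So
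$$\phi_\iota(\omega_{j+1})=-\phi_\iota(\omega_j)\geq1-2c_\iota+2d>0.$$
Applying $\sigma_\iota$ changes only the coefficient $c_\iota$, which becomes $c_\iota-\phi_\iota(\omega_j)\geq1-c_\iota+2d>d$. This completes the induction. As $\phi_{\iota_s}(\omega)<0$, we get $\omega_s\neq\omega$, and the claim follows.

Give the edge $ge_i$ the label $\iota(ge_i)=gC_i$. This is well defined because $G_{e_i}\leq C_i$. Inverse edges lie in different orbits, so they have different labels. Distinct edges with the same origin also have different labels, because $C_i\cap G_{o(e_i)}=G_{e_i}$. For a path $d_1,\ldots,d_s$ in $T$ from $v$ to $w$ put
$$\gamma(v,w)=\sigma_{\iota(d_1)}\sigma_{\iota(\bar d_1)}\cdots\sigma_{\iota(d_s)}\sigma_{\iota(\bar d_s)}.$$
Backtracks cancel, so this depends only on $v$ and $w$. We have
$$\gamma(v,w)\gamma(w,w')=\gamma(v,w'),\qquad g\gamma(v,w)g^{-1}=\gamma(gv,gw).$$
The claim, applied to the geodesic, shows that $\gamma(v,w)\neq1$ for $v\neq w$.

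Fix $v$. By the last two identities, $\rho(g)=\gamma(v,gv)\,g$ defines a second representation of $G$ on $E$. Take its direct sum with the original one. An element $g$ of the kernel acts trivially on $E$ and has $\gamma(v,gv)=1$. For any vertex $w$ we then get $\gamma(w,gw)=\gamma(w,v)\gamma(v,gv)\gamma(v,w)=1$, and so $gw=w$. \qed

\begin{lemma}\label{kernel}
If there is a homomorphism $\pi:G\ar\GL_n(k)$ with $\ker\pi\cap G_{o(e)}=G_e$, then $e$ is $k$-detected.
\end{lemma}

\pr Let $M$ consist of the polynomials over $k$ of degree at most two in the entries of an $n\times n$ matrix $X$, with $(gq)(X)=q(\pi(g)^{-1}X)$. Let $x=\|X-1\|^2$ be the sum of the squares of the entries of $X-1$, and let $f$ be evaluation at the identity matrix. The group $\ker\pi$ acts trivially on $M$, and $f(gx)=\|\pi(g)^{-1}-1\|^2>0$ for $g\notin\ker\pi$. So $C=\ker\pi$. \qed

\bigskip

For the rest of this section $G$ is the fundamental group of a finite reduced graph of finitely generated virtually abelian groups, and $T$ is its standard tree. Let $\cF$ be the forest formed by all vertices of $T$ and those edges $e$ for which $G_e=G_{o(e)}$ or $G_e=G_{t(e)}$. Collapsing the components of $\cF$ gives a $G$-tree $T'$. Its vertices are these components, and its edges are the edges outside $\cF$.

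The next proposition extends the theorem of Hoda, Wise and Woodhouse \cite{hww} that residually finite tubular groups are virtually primitive. See also \cite{rtv2}.

\begin{proposition}\label{structure}
If $G$ is residually finite, it has a normal subgroup $N$ of finite index with the following properties, for every component $P$ of $\cF$.
\begin{enumerate}
\item The groups $N_v$, $v\in P$, are free abelian and commensurable, and their union $U_P$ is an abelian group.
\item If $e\notin\cF$ and $o(e)\in P$, then $N_e$ is isolated in $U_P$.
\end{enumerate}
\end{proposition}

\pr We use the profinite topology of $G$, which is Hausdorff. Let $C$ be the centralizer in $G_v$ of an abelian subgroup of finite index. It is relatively closed and of finite index in $G_v$, hence relatively open. It is finitely generated and centre-by-finite, so it has a finite normal subgroup with free abelian quotient. There are finitely many orbits of vertices, so we can choose a normal subgroup $N$ of finite index such that all $N_v$ are free abelian.

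Let an edge of $\cF$ join $v$ and $w$, with $G_w\leq G_v$. It covers a loop, so $N_w$ is a conjugate of $N_v$ contained in $N_v$. Hence it has finite index in $N_v$, and the two groups have the same image in every finite quotient of $G$. So all $N_v$, $v\in P$, have the same closure $\Lambda_P$, which is abelian. Finitely many commuting elements, each fixing a vertex of the tree $P$, have a common fixed vertex in $P$. Thus $U_P$ is a group, and (1) holds. It remains true for all smaller $N$.

Let $e\notin\cF$ go from $v\in P$ to $w\in P'$. We claim that $N_e$ is relatively closed in $U_P$. Suppose that $a\in U_P\setminus N_e$ lies in the closure of $N_e$, and hence in $\Lambda_{P'}$. Choose $z\in G_w\setminus G_e$. It normalizes $N_w$ and therefore $\Lambda_{P'}$, so $[a,zaz^{-1}]=1$. But this commutator is an alternating product at the edge $e$ of $T'$. The claim follows.

Let $d$ be a common multiple of the indices $[N_{o(f)}:N_f]$, $f\in\cF$. The group $U_P$ is torsion-free, and each of its elements has a $d^j$-th power in $N_v$ for some $j$. So $U_P$ embeds in $N_v\otimes\Z[1/d]$. Let $I$ be the isolated closure of $N_e$ in $U_P$. Then $I/N_e$ has the finite subgroup $(I\cap N_v)/N_e$, and the quotient by it embeds in a finite power of $\Z[1/d]/\Z$. Hence $I/N_e$ satisfies the minimal condition on subgroups.

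As $N'$ runs over the finite index normal subgroups of $G$ inside $N$, the groups $I\cap N'N_e$ form a downward directed family. By the claim its intersection is $N_e$. So one of its members equals $N_e$, and then $I\cap N'=N'_e$. Thus $N'_e$ is isolated in $U_P\cap N'$, and this persists when $N'$ is made smaller. Since there are finitely many orbits of edges, one $N'$ serves for all $e$. We replace $N$ by it. \qed

\begin{theorem}\label{main}
Let $G$ be the fundamental group of a finite reduced graph of finitely generated virtually abelian groups. The following are equivalent.
\begin{enumerate}
\item $G$ is linear over some commutative ring.
\item $G$ is residually finite and satisfies {\rm (F)}.
\item $G$ is $\Q[u]$-linear.
\end{enumerate}
Moreover, $G$ is $\Z$-linear if and only if these conditions hold and there is no ascending loop.
\end{theorem}

\pr Clearly (3) implies (1). Finitely generated commutative rings are residually finite, so (1) implies (2) by Proposition \ref{necessary}.

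Assume (2) and take $N$ as in Proposition \ref{structure}. Its action on $T$ gives a finite graph of free abelian groups which satisfies (F). If there is no ascending loop, then $N_e=N_{o(e)}$ for every $e\in\cF$, so this graph of groups is primitive. In that case put $k=R=\Z$. Otherwise put $k=\Q$ and $R=\Q[u]$. We show that $G$ is $R$-linear. Let $\pi_0$, $N^e$ and $\pi_e$ be given by Proposition \ref{affine}.

Let $\nu:N\ar\pi_1(N\backslash T)$ be the natural map, and embed this free group in $\SL_2(\Z)$. For a component $P$ of $\cF$, with stabilizer $N_P$, the quotient $N_P\backslash P$ is a subgraph of $N\backslash T$. Its fundamental group $N_P/U_P$ therefore injects into $\pi_1(N\backslash T)$, that is,
$$\ker\nu\cap N_P=U_P.$$
Since $U_P$ is a union of vertex stabilizers, $\pi_0\oplus\nu$ is injective on $N_P$.

Let $e\notin\cF$ and $o(e)\in P$. If $a\in U_P\cap\ker\pi_e$, then a positive power of $a$ lies in $N_{o(e)}$, and a further power lies in $N_e$. As $N_e$ is isolated in $U_P$, we get $a\in N_e$. Hence
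$$\ker(\pi_e\oplus\nu)\cap N_P=N_e.$$
Let $H$ be a finite index normal subgroup of $N$ contained in $N^e$ for one edge $e$ from each $N$-orbit. Apply Lemma \ref{kernel} to the restrictions of these $\pi_e\oplus\nu$ to $H$, and to their conjugates under $N$. It shows that every edge of $T'$ is $k$-detected for the action of $H$. By Theorem \ref{reflections}, $H$ has a representation over $R$ whose kernel lies in $N_P$. Its sum with $\pi_0\oplus\nu$ is faithful on $H$, and the induced representation is faithful on $G$. This proves (3), and it proves $\Z$-linearity when there is no ascending loop.

Finally, suppose that $G$ is $\Z$-linear and has an ascending loop. Then $gG_vg^{-1}\subsetneq G_v$ for two vertices $v$ and $gv$ joined by an edge of $\cF$. Take $N$ as in Proposition \ref{structure}. Since $[G_v:N_v]=[G_{gv}:N_{gv}]$, we also have $gN_vg^{-1}\subsetneq N_v$. The groups $g^{-j}N_vg^j$, $j\geq0$, form a strictly ascending chain in one abelian group $U_P$. This is impossible, because abelian subgroups of $\GL_n(\Z)$ are finitely generated (see \cite[Chapter 2]{segal}). \qed

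\section{Some further consequences}

Suppose first that the vertex groups are abelian, and let $Y$ be the underlying graph. The kernel of $G\ar\pi_1(Y)$ is the fundamental group of a tree of groups over the universal cover $\tilde Y$. Its abelianization $X$ is a direct limit of iterated pushouts of abelian groups along monomorphisms, so every vertex stabilizer embeds in $X$. In particular, an element of $G_{o(e)}$ fixes $e$ exactly when its image lies in the image of $G_e$. Following the geodesic from $v$ to $w$, we obtain:
\begin{itemize}
\item[($*$)] for $w\neq v$, the image of $G_v\cap G_w$ in $X$ is the intersection of the edge groups of a finite subtree of $\tilde Y$ which contains the image of $v$.
\end{itemize}

\begin{corollary}\label{trees}
The fundamental group of a finite tree of finitely generated abelian groups is $\Z$-linear.
\end{corollary}

\pr We may assume that the tree is reduced. It has no loops, and (F) follows from ($*$). Let $m\geq1$ annihilate the torsion subgroups of $X$ and of all $X/G_e$. Then $X^m$ is torsion-free, and $X^m\cap G_e$ is isolated in $X^m$. So the preimage of $X^m$, which has finite index in $G$, is the fundamental group of a primitive graph of free abelian groups. By Lemma \ref{rf}, $G$ is residually finite, and Theorem \ref{main} applies. \qed

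\begin{corollary}\label{automatic}
Let $G$ be as in Theorem \ref{main}, and suppose that one of the following holds.
\begin{enumerate}
\item The vertex groups are abelian and the graph is a circuit.
\item The edge groups are finite or virtually cyclic.
\item The vertex groups are undistorted in $G$.
\end{enumerate}
Then $G$ is linear if and only if it is residually finite. If it is residually finite, then it is $\Z$-linear unless there is an ascending loop, and in case {\rm (3)} there is none.
\end{corollary}

\pr We assume that $G$ is residually finite and verify (F).

(1) Here $\tilde Y$ is a line. By ($*$) there are descending chains $(A_i)$ and $(B_j)$ of subgroups of $G_v$ such that each $G_v\cap G_w$ is some $A_i\cap B_j$. The ranks in each chain stabilize, so each chain meets finitely many commensurability classes.

(2) Conjugation by an abelian subgroup of finite index in $G_v$ preserves the commensurability class of every subgroup of $G_v$. So the stabilizers of the edges at $v$ lie in finitely many classes. For $w\neq v$, the group $G_v\cap G_w$ is finite or has finite index in one of these stabilizers.

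(3) Take $N$ as in Proposition \ref{structure}. The stable word length $\lim|g^n|/n$ is invariant under conjugation. Since $N_v$ is free abelian and undistorted, it has finitely many elements of bounded stable length. So $N_v$ contains only finitely many conjugates of any finitely generated subgroup. An ascending loop would give a strictly descending chain of conjugates of $N_v$, so there is none. Hence $N_e$ is isolated in $N_{o(e)}$ for all $e$.

Consider the pointwise stabilizers in $N$ of the segments of $T$. When a segment is extended by one edge, its stabilizer either is unchanged or drops in rank. So each such group is a vertex stabilizer or has the form $A\cap N_e$, where $A\leq N_{o(e)}$ is a segment stabilizer of larger rank. There are finitely many orbits of edges $e$, and $N_{o(e)}$ contains finitely many members of each conjugacy class of subgroups. By descending induction on the rank, segment stabilizers lie in finitely many conjugacy classes. Each $N_v$ therefore contains finitely many of them. \qed

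\bigskip

A single loop in case (1) gives the theorem of \cite{mrv}. Case (2) shows that every residually finite tubular group is $\Z$-linear. By Lemma \ref{rf} this includes Gersten's group
$$\<a,b,s,t\mid[a,b]=1,\ sas^{-1}=ab,\ tat^{-1}=ab^{-1}\>.$$
Case (3) applies whenever $G$ is a CAT(0) group, since finitely generated abelian subgroups of such groups are undistorted \cite{bh}.

Theorem \ref{reflections} can also be used when the vertex groups are not virtually abelian.

\begin{theorem}\label{graphmanifold}
The fundamental group of a closed orientable irreducible non-geometric graph manifold is $\Z$-linear.
\end{theorem}

\pr We pass freely to subgroups of finite index. By \cite{kl} (see also \cite{wy}), a finite cover of the manifold is made of blocks $\Sigma_v\times S^1$, where $\Sigma_v$ is a compact orientable surface of positive genus with non-empty boundary. So we may assume that our group $G$ has vertex groups $G_v=F_v\times\<z_v\>$, where $F_v=\pi_1(\Sigma_v)$. There is one edge at $v$ for each boundary curve $c$ of $\Sigma_v$, with group $\<c\>\times\<z_v\>$. In each edge group the two fibres $z_{o(e)}$ and $z_{t(e)}$ generate a subgroup of finite index. Let $B$ be a common multiple of these indices.

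We use the following observation. Let $H=\<h_1,h_2\>$ be a group in which $\eta=[h_1,h_2]$ is central.
\begin{itemize}
\item[($**$)] Homomorphisms from the edge groups at $v$ to $\<\eta\>$ which agree on $z_v$ extend to a homomorphism $G_v\ar H$.
\end{itemize}
Indeed, $F_v$ has the single defining relation $\prod[a_j,b_j]=\prod c_l$. If the right side is to map to $\eta^n$, send $a_1$ to $h_1^n$, $b_1$ to $h_2$, and the other $a_j,b_j$ to $1$.

Glue ideal hyperbolic triangles without shear, following an ideal triangulation of the interior of $\Sigma_v$. This realizes $F_v$ as a finite index subgroup of ${\rm PSL}_2(\Z)$. As $F_v$ is free, we can lift it to $\SL_2(\Z)$. Each boundary subgroup $\<c\>$ is then the stabilizer in $F_v$ of a rational line, and $c$ is conjugate in $\SL_2(\Z)$ to $\pm\zeta^n$, where $\zeta=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $n\neq0$.

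Next we take a cover in the manner of Hempel \cite{hempel}. Let $m=4B$. By ($**$), $G_v$ maps to the Heisenberg group over $\Z/m$ so that $z_v$ is killed and every boundary curve has order $m$. Combine this with the projection to $\<z_v\>/\<z_v^m\>$. The kernel has the form $F_v'\times\<z_v^m\>$ and meets each adjacent $G_e$ in $G_e^m$. The quotients form a graph of finite groups. Replace $G$ by the preimage of a free normal subgroup of finite index in its fundamental group. The new graph of groups has all the properties above, with the same $B$. In addition, each boundary curve is conjugate in $\SL_2(\Z)$ to a power of $\zeta^{4B}$. Pulling back to a finite cover of the underlying graph, we may also assume that this graph has no circuits of length at most four.

Let $\Gamma\leq\GL_3(\Z[i])$ be the group preserving the hermitian form
$$\beta(y,y')=i(y_1\overline{y'_3}-y_3\overline{y'_1})+y_2\overline{y'_2},$$
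which has signature $(2,1)$. It contains $\SL_2(\Z)$, acting on the first and third coordinates. It also contains
$$h_1=\begin{pmatrix}1&1+i&i\\0&1&1+i\\0&0&1\end{pmatrix},\qquad
h_2=\begin{pmatrix}1&-1+i&i\\0&1&1-i\\0&0&1\end{pmatrix}.$$
The commutator $\eta=[h_1,h_2]=\zeta^4$ is central in $H=\<h_1,h_2\>$.

Fix a vertex $v$ of the graph. We extend the map $G_v\ar F_v\leq\SL_2(\Z)$ to a homomorphism $\rho:G\ar\Gamma$. Let $e$ go from $v$ to $w$. There is a conjugate $(H_e,\eta_e)$ of the pair $(H,\eta)$ with $\rho(G_e)\leq\<\eta_e^B\>$. In particular $\rho(z_w)\in\<\eta_e^B\>$. Let $e'\neq\bar e$ go from $w$ to $w'$. By the choice of $B$, there is a homomorphism $G_{e'}\ar\<\eta_e\>$ with $z_w\mapsto\rho(z_w)$ and $z_{w'}\mapsto1$. Do this for all such $e$ and $e'$, and map all remaining edge groups trivially. Since there are no short circuits, different paths $e$ and $ee'$ end at different vertices, none of which is $v$. So these prescriptions are consistent, and by ($**$) they extend to homomorphisms from $G_w$ and $G_{w'}$ to $H_e$. Sending all other vertex groups and all stable letters to $1$, we obtain $\rho$.

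Let again $e$ be an edge at $v$, and let $\xi=(\xi_1,0,\xi_3)$ be a primitive integer vector fixed by $\rho(G_e)$. It is isotropic for $\beta$. Let $M$ be the $\Z$-module of hermitian forms with coefficients in $\Z[i]$, viewed as functions $\Z[i]^3\ar\Z$, on which $G$ acts through $\rho$. Let $x(y)=|\beta(y,\xi)|^2$, and let $f$ be evaluation at $\xi$. Then
$$f(gx)=|\beta(\xi,\rho(g)\xi)|^2\geq0.$$
There are no isotropic planes, so this vanishes exactly when $\rho(g)\xi$ is proportional to $\xi$. The factor is then a unit of $\Z[i]$, and so $g$ fixes both $x$ and $f$. Within $G_v$ this happens precisely for $g\in G_e$.

Thus every edge is $\Z$-detected. An element acting trivially on the standard tree lies in all edge stabilizers, hence in $\<z_v\>$ for every vertex $v$ of the tree. It is trivial, because adjacent fibres are independent. So the representation of Theorem \ref{reflections} is faithful. \qed

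\begin{corollary}\label{three}
The fundamental group of every compact $3$-manifold is $\Z$-linear.
\end{corollary}

\pr A manifold with boundary is a retract of its double, so we may assume that the manifold is closed, and also that it is orientable. Free products of $\Z$-linear groups are $\Z$-linear \cite[Corollary 1.10]{dgk}, so we may assume that it is prime. We now use geometrization. Seifert and Sol manifolds have $\Z$-linear groups (see \cite{afw}). Hyperbolic manifolds \cite{agol} and manifolds with a hyperbolic JSJ piece \cite{pw} have virtually special, and hence $\Z$-linear, groups. The remaining case is Theorem \ref{graphmanifold}. \qed

\end{document}
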